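# Gibbard's theorem for cardinal utilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gibbard proved in 1977 that every strategyproof randomized voting rule that uses only rankings is a probability mixture of unilateral and duple rules. The characterization of strategyproof rules that use von Neumann–Morgenstern utilities has remained open. We give one, valid up to null sets and with no unanimity or regularity assumption: the strategyproof rules are exactly the limits of *signed* mixtures of unilaterals and duples that satisfy an explicit matrix inequality. For three alternatives, probability mixtures suffice. For four or more, both signs and limits are necessary. We deduce that, with $m$ alternatives, the optimal distortion of truthful cardinal voting is $\Theta(\sqrt{m\log m})$ for unit-sum utilities and $\Theta(m^{2/3})$ for unit-range utilities. The proof adapts the transform argument behind Li's locality theorem for truthful scheduling.

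## 1. Introduction

### The model

There are $n$ voters and $m\ge3$ alternatives. Let $\Delta\subset\mathbb R^m$ be the simplex of lotteries and $o$ the uniform lottery. Put $E=\{x\in\mathbb R^m:\sum_a x_a=0\}$ and $d=m-1$. Nonconstant expected-utility preferences correspond to points of the unit sphere $\mathbb S\subset E$.

A *rule* is any map $q:\mathbb S^n\to\Delta$. We extend it to $(E\setminus\{0\})^n$ by invariance under positive scaling of each argument. It is *strategyproof* (SP) if
$$u_i\cdot q(u_i,u_{-i})\ \ge\ u_i\cdot q(v,u_{-i})\qquad\text{for all }i,u,v.$$
We use the same term for other vector-valued maps. A rule is *anonymous* if it is invariant under permutations of the voters, and *neutral* if it commutes with permutations of the alternatives.

A *unilateral* is a rule that depends on one voter only. Write $C_\theta(u)=\{i:u_i\cdot\theta>0\}$. Following Barberà, Bogomolnaia and van der Stel [1], a *duple* is a monotone vote between two fixed lotteries $x,y$:
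$$u\mapsto y+\alpha\big(C_{x-y}(u)\big)(x-y),\qquad \alpha:2^{[n]}\to[0,1]\text{ nondecreasing}.$$
Duples are SP. A *Gibbard mixture* is a rule that agrees almost everywhere (a.e.) with a probability mixture, possibly an integral, of SP unilaterals and duples.

### Previous results

Gibbard [9] characterized the SP rules that depend only on strict rankings. In [10] he treated dominant-strategy game forms with *finite* strategy sets. He decomposed them into unilateral game forms and game forms with two possible outcomes.

For cardinal reports, Hylland [11] proved that unanimous SP rules are random dictatorships; see also [5]. Barberà, Bogomolnaia and van der Stel [1] introduced the class of mixtures above and showed that sufficiently smooth SP rules are mixtures of unilaterals. The general case remained unresolved. As Filos-Ratsikas and Miltersen [8] put it, "a characterization for the cardinal case is still an open problem".

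This also left gaps in the welfare guarantees of truthful voting. Normalize utilities to be *unit-sum* (nonnegative with sum 1) or *unit-range* (minimum 0 and maximum 1). The *distortion* of a rule is the worst-case ratio of the optimal total utility to the rule's expected total utility.

- **Unit-sum.** The harmonic rule of [4] is SP and has distortion $O(\sqrt{m\log m})$, which is optimal among ordinal SP rules [2]. For general SP rules, Bhaskar and Ghosh [3] proved $\Omega(\sqrt m)$ and left the gap open.
- **Unit-range.** An ordinal SP rule has distortion $O(m^{2/3})$ ([12], with a detailed proof in [7, §2.3]). The matching lower bound was known only for ordinal rules and mixtures of unilaterals [8]. For general rules only weaker bounds were known, such as the impossibility of guaranteeing a 0.94 fraction of the optimum [8].

### New results

Call a map $p:\mathbb S^n\to o+E$ *regular* if
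$$p(u)=o+\sum_{i=1}^n\nabla h_i(u_i)+\int_{\mathbb S}\theta\,\phi\big(\theta,C_\theta(u)\big)\,d\theta. \tag{1}$$
Here each $h_i:E\to\mathbb R$ is positively 1-homogeneous and $C^2$ away from $0$, and $\phi(\cdot,C)$ is a continuous real function for each coalition $C$. We do not require $h_i$ to be convex or $\phi$ to be monotone.

Put $\partial_i\phi(\theta,C)=\phi(\theta,C\cup\{i\})-\phi(\theta,C\setminus\{i\})$. Call $p$ *admissible* if it takes values in $\Delta$ and
$$M_i(u):=\nabla^2h_i(u_i)+\int_{\mathbb S\cap u_i^\perp}\theta\theta^{\top}\,\partial_i\phi\big(\theta,C_\theta(u)\big)\,d\theta\ \succeq\ 0 \tag{2}$$
for every $i$ and every $u\in\mathbb S^n$ with $u_j\ne\pm u_i$ for all $j\ne i$. Integrals use surface measure, which on a two-point sphere is counting measure.

Let $r=1/\sqrt{m(m-1)}$ be the inradius of $\Delta$. The rule $q^{\rm ball}(u)=o+\frac rn\sum_iu_i$ lets a random voter choose from the inscribed ball.

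**Theorem 1 (characterization).**

(a) A rule agrees a.e. with an SP rule if and only if it is an a.e. limit of admissible maps.

(b) Every admissible map agrees a.e. with $(1+t)q'-t\,q^{\rm ball}$ for some Gibbard mixture $q'$ and some $t\ge0$.

**Theorem 2 (when Gibbard's decomposition holds).** Let $n\ge2$.

(a) If $m=3$, every SP rule is a Gibbard mixture.

(b) If $m\ge4$, some SP rules are not Gibbard mixtures. In fact, a Baire-generic SP rule, in the $L^2$ metric, is not even a signed mixture of SP unilaterals and duples with finite total weight.

(c) If $m\ge5$, some SP rule is not a.e. of the form
$$\sum_i\lambda_if_i(u_i)+\sum_{a<b}\lambda_{ab}\,g_{ab}(u), \tag{3}$$
where the weights are nonnegative, the $f_i$ and $g_{ab}$ are *arbitrary* lottery-valued maps, and $g_{ab}$ is supported on $\{a,b\}$.

The components in (c) need not be SP. So the finiteness assumption in Gibbard's 1978 theorem cannot be dropped.

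**Theorem 3 (domination by one-voter rules).** For every anonymous SP rule $q$ there is a one-voter SP rule $F$, neutral if $q$ is, such that
$$q_a(u)\ \le\ \frac1n\sum_{i=1}^n\big[F_a(u_i)+F_a(-u_i)\big]$$
for every alternative $a$ and every continuity point $u$ of $q$. Almost every profile is a continuity point.

**Theorem 4 (tight distortion).** For $n\ge m$, every SP rule has distortion $\Omega(\sqrt{m\log m})$ for unit-sum utilities and $\Omega(m^{2/3})$ for unit-range utilities.

Both bounds match the ordinal rules cited above, so cardinal ballots give no asymptotic advantage to truthful rules. By comparison, manipulable ordinal rules achieve $\Theta(\sqrt m)$ in both settings [6].

**Scope.** Like [9], Theorem 1 does not describe tie-breaking: it determines a rule only outside a null set. We do not decide whether the weak decomposition (3) always exists when $m=4$.

### The method

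Li [13] proves his scheduling lower bound by expressing truthfulness through potentials and isolating the interactions among jobs. A Laplace transform turns the constraints on these interactions into an overdetermined linear system, which forces the high-order ones to vanish. This leads to a locality theorem, after which an instance that is hard for local mechanisms is hard for all mechanisms.

We apply this idea to interactions among *voters*, using a Gaussian-weighted Laplace transform. Two facts replace Li's feasibility equation: all voters share one outcome, and preferences are scale invariant. The resulting system has nonzero solutions, and these are exactly the formal combinations of duples (Proposition 8).

The use of convex potentials goes back to Rochet [14]. Smoothing by rotations and the Hessian formula in Lemma 6 are classical in convex geometry, where they appear in the theory of generalized zonoids [15].

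## 2. Preliminaries

The space $\Delta^{\mathbb S^n}$ is compact in the product topology, and the SP rules form a closed subset. Taking cluster points shows that an a.e. limit of SP rules agrees a.e. with an SP rule. Likewise, an SP rule defined only on tie-free preferences extends to $\mathbb S^n$: approximate each preference by a fixed tie-free sequence, constant when possible, and take a cluster point.

Let $\delta_a=e_a-o$, and let $u^a$ be the profile in which everyone reports $-\delta_a$. For an SP map $q$ with constant coordinate sum,
$$q_a(u_i,u_{-i})\ge q_a(-\delta_a,u_{-i}),\qquad\text{and hence}\qquad q_a(u)\ge q_a(u^a). \tag{4}$$

**Lemma 5.** Every SP rule is continuous at almost every profile. In particular, it is Lebesgue measurable.

*Proof.* We use induction on $n$, the case $n=0$ being trivial. Write $u=(v,w)$, where $v$ is the first report. The function $V_w(v)=\sup_{v'}v\cdot q(v',w)$ is convex and 1-Lipschitz on $E$. By SP, $V_w(v)=v\cdot q(v,w)$, and $q(v,w)-o$ is a subgradient at $v$.

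By induction, for almost every $w$, all the rules $q(v,\cdot)$ with $v$ in a fixed countable dense set are continuous at $w$. For such $w$, if $(v^t,w^t)\to(v,w)$, then $V_{w^t}\to V_w$ locally uniformly. Every limit point of $q(v^t,w^t)-o$ is therefore a subgradient of $V_w$ at $v$. Thus $q$ is continuous at $(v,w)$ whenever $V_w$ is differentiable at $v$, which holds for almost every $v$. The discontinuity set of any function is Borel, so Fubini's theorem applies. ∎

The SP unilaterals and duples form a compact subset of $L^2(\mathbb S^n;\mathbb R^m)$. Indeed, duples depend continuously on $(x,y,\alpha)$. An SP unilateral is a.e. $o$ plus the gradient of a convex, homogeneous, 1-Lipschitz function. Any sequence of such functions has a locally uniformly convergent subsequence, along which the gradients converge a.e. Consequently **the set of Gibbard mixtures is closed in $L^2$**.

**Lemma 6.** A regular map is continuous. It is SP if and only if (2) holds.

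*Proof.* Continuity follows from dominated convergence. Fix $i$ and $u_{-i}$. The function $b(\theta)=\partial_i\phi(\theta,C_\theta(u))$ does not depend on $u_i$. Up to an additive constant, $p(v,u_{-i})=\nabla H(v)$, where
$$H(v)=h_i(v)+\int_{\mathbb S}(v\cdot\theta)_+\,b(\theta)\,d\theta .$$
By Euler's identity, voter $i$'s incentive constraints read
$$H(v)\ge H(v')+(v-v')\cdot\nabla H(v').$$
They therefore say that $H$ is convex.

Let $v\in\mathbb S$ differ from every $\pm u_j$, $j\neq i$. Then $b$ is bounded, and it is continuous at almost every point of $\mathbb S\cap v^\perp$. Write $\theta=\eta\cos s+v\sin s$ with $\eta\in\mathbb S\cap v^\perp$, so that $d\theta=\cos^{d-2}s\,ds\,d\eta$. For $x\perp v$, we have $(v+tx)\cdot\theta>0$ exactly when $s>-\arctan(t\,x\cdot\eta)$. By dominated convergence, the derivative of $\nabla H$ at $v$ in direction $x$ is $M_i(v,u_{-i})x$. By homogeneity, this holds for every $x\in E$.

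So convexity implies (2). Conversely, assume (2). On any line missing the origin, $H$ is $C^1$ and has a nonnegative second derivative outside a finite set. It is therefore convex on such lines, and by continuity on all lines. ∎

The same proof shows that $H$ is locally convex on any open cone in $E\setminus\{0\}$ where (2) holds.

**Lemma 7.** A $\Delta$-valued regular map with every $h_i$ convex and every $\phi(\theta,\cdot)$ nondecreasing is a Gibbard mixture.

*Proof.* Each piece $\pi(u)=\nabla h_i(u_i)$ or $\pi(u)=\theta\phi(\theta,C_\theta(u))$ is SP and $E$-valued. Subtract the constant vector $(\pi_a(u^a))_a$ from it. By (4), the result is nonnegative, and it has constant coordinate sum. It is therefore a nonnegative multiple of an SP unilateral or a duple.

The map $p$ is the sum and integral of these shifted pieces, plus the nonnegative constant vector $(p_a(u^a))_a$. Summing coordinates shows that the weights total one. ∎

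## 3. The interactions of a strategyproof rule

Let $G=(G_1,\dots,G_n)$ be a standard Gaussian vector in $E^n$. For a bounded measurable scale-invariant map $Q$ with values in $E$, define
$$\widehat Q(z)=\mathbb E\,Q(z+G)=e^{-|z|^2/2}\,\mathbb E\big[Q(G)e^{z\cdot G}\big].$$
For $k\in\mathbb Z_{\ge0}^n$, let
$$T_k(Q)=\nabla_1^{k_1}\cdots\nabla_n^{k_n}\widehat Q(0)\in E^{\otimes(|k|+1)}.$$
This tensor has $|k|=\sum_i k_i$ derivative slots and one output slot.

The entries of the $T_k$ are the Hermite coefficients of $Q$. They are continuous linear functionals on $L^2$, and together they determine $Q$ a.e. The conditional expectation $\mathbb E[Q\mid u_i]$ retains exactly those $T_k$ with $\operatorname{supp}k\subseteq\{i\}$.

We first compute these tensors for the maps
$$D_{S,\theta}(u)=\theta\prod_{i\in S}\operatorname{sgn}(u_i\cdot\theta),\qquad S\subseteq[n],\ \theta\in\mathbb S.$$
Let $\sigma(x)=\mathbb E\operatorname{sgn}(x+\gamma)$ for a standard normal $\gamma$, and put $c_\ell=\sigma^{(\ell)}(0)$. Since $\sigma''=-x\sigma'$,
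$$c_0=0,\qquad c_1\neq0,\qquad c_{\ell+2}=-\ell c_\ell. \tag{5}$$
So $c_\ell\ne0$ exactly when $\ell$ is odd. Write $c_k=\prod_{i\in\operatorname{supp}k}c_{k_i}$. Since $\widehat D_{S,\theta}(z)=\theta\prod_{i\in S}\sigma(z_i\cdot\theta)$,
$$T_k(D_{S,\theta})=\begin{cases}c_k\,\theta^{\otimes(|k|+1)}&\text{if }\operatorname{supp}k=S,\\0&\text{otherwise.}\end{cases} \tag{6}$$

Let $\mathcal P_S$ be the space of polynomial functions on $\mathbb S$ with $P(-\theta)=(-1)^{|S|+1}P(\theta)$.

**Proposition 8.** Let $q$ be SP, let $Q=q-o$, and let $|S|\ge2$. There is a unique linear functional $\mu_S$ on $\mathcal P_S$ such that, for every $k$ with support $S$,
$$T_k(Q)=\begin{cases}c_k\,\mu_S\big(\theta^{\otimes(|k|+1)}\big)&\text{if $k_i$ is odd for all }i\in S,\\0&\text{otherwise.}\end{cases}$$
Here $\mu_S$ is applied entrywise.

*Proof.* Write $T_k=T_k(Q)$, and let $\mathbf i,\mathbf j$ be the unit multi-indices of voters $i,j$.

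*Step 1: each $T_k$ is fully symmetric.* The potential $V_i(u)=u_i\cdot Q(u)$ is Lipschitz in $u_i$ with gradient $Q$ a.e. Hence $\widehat Q(z)=\nabla_i\,\mathbb E V_i(z+G)$ for every $i$. So the output slot of $T_k$ can be exchanged with any derivative slot. These transpositions generate all permutations of the slots. In particular, the trace $\operatorname{tr}T_k$ does not depend on which two slots are contracted.

*Step 2: scale invariance determines the traces.* We have
$$\mathbb E\,Q(z_i+\sqrt t\,G_i,\ z_{-i}+G_{-i})=\widehat Q(z_i/\sqrt t,\ z_{-i}).$$
The left side solves the heat equation in $(z_i,t)$. Differentiating at $t=1$ gives $\operatorname{tr}\nabla_i^2\widehat Q=-z_i\cdot\nabla_i\widehat Q$. Taking derivatives at $z=0$ yields
$$\operatorname{tr}T_{k+2\mathbf i}=-k_iT_k. \tag{7}$$

*Step 3: the system is overdetermined.* For $i\ne j$, equation (7) computes the trace of $T_{k+2\mathbf i+2\mathbf j}$ in two ways. By Step 1 the answers agree, so
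$$k_j\,T_{k+2\mathbf i}=k_i\,T_{k+2\mathbf j}\qquad\text{for every }k. \tag{8}$$

Suppose $k_i\ge2$ is even and $k_j\ge1$ for some $j\neq i$. Applying (8) to $k-2\mathbf i$ gives
$$k_jT_k=(k_i-2)\,T_{k-2\mathbf i+2\mathbf j}.$$
Induction on $k_i$ shows that $T_k=0$.

Now consider the indices with support $S$ whose nonzero entries are all odd, and put $N_k=T_k/c_k$. Equations (5), (7) and (8) give
$$N_{k+2\mathbf i}=N_{k+2\mathbf j},\qquad \operatorname{tr}N_{k+2\mathbf i}=N_k\qquad(i,j\in S).$$
Any two such indices with the same sum are connected by transfers of two units. Hence $N_k=N^{(\ell)}$ depends only on $\ell=|k|+1$, and $\operatorname{tr}N^{(\ell+2)}=N^{(\ell)}$.

*Step 4: the functional.* Let $P\in\mathcal P_S$. For every large $\ell\equiv|S|+1\pmod 2$ there is a unique symmetric tensor $A$ with $P(\theta)=\langle A,\theta^{\otimes\ell}\rangle$ on $\mathbb S$. Define $\mu_S(P)=\langle A,N^{(\ell)}\rangle$. Replacing $\ell$ by $\ell+2$ replaces $A$ by the symmetrization of $A\otimes I$. The trace identity shows that the value is unchanged. So $\mu_S$ is well defined, and it is the only functional with the stated property. ∎

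For fixed $P$, the number $\mu_S(P)$ is a finite linear combination of Hermite coefficients. It is therefore given by a continuous linear functional of $q\in L^2$.

## 4. Proof of Theorem 1

**(a)** Admissible maps are SP by Lemma 6, so their a.e. limits agree a.e. with SP rules.

Conversely, let $q$ be SP and $Q=q-o$. We smooth $Q$ so that each $\mu_S$ acquires a density. For $g$ in the orthogonal group $O(E)$, put
$$(gQ)(u)=g\,Q(g^{-1}u_1,\dots,g^{-1}u_n).$$
This map is SP, and $T_k(gQ)=g^{\otimes(|k|+1)}T_k(Q)$.

Let $\kappa_N(g)$ be the probability density on $O(E)$ proportional to $(d+\operatorname{tr}g)^N$. It is invariant under inversion and conjugation, and it concentrates at the identity as $N\to\infty$. Define
$$Q_N=\int\kappa_N(g)\,gQ\,dg,\qquad (L_NP)(\theta)=\int\kappa_N(g)P(g\theta)\,dg .$$

The operator $L_N$ preserves each space of spherical harmonics of a fixed degree, and it annihilates all but finitely many of them. Indeed, these spaces are pairwise inequivalent irreducible representations of $O(E)$, while $\kappa_N$ is a multiple of the character of a finite-dimensional representation.

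It follows that $\mu_S\circ L_N$ is integration against some polynomial $\psi_S\in\mathcal P_S$. By Proposition 8 and (6), the maps $Q_N$ and
$$R_S=\int_{\mathbb S}\psi_S(\theta)D_{S,\theta}\,d\theta$$
have the same tensors $T_k$ for all $k$ with support $S$.

Next, $\mathbb E[Q\mid u_i]$ is a one-voter SP map, so it is a.e. the gradient of a convex 1-homogeneous function $b_i$. Hence $\mathbb E[Q_N\mid u_i]=\nabla h_i$, where $h_i$ is the 1-homogeneous extension of the polynomial $L_Nb_i$. Comparing all Hermite coefficients gives
$$Q_N(u)=(1-n)\,\mathbb EQ_N+\sum_i\nabla h_i(u_i)+\sum_{|S|\ge2}R_S(u)\quad\text{a.e.} \tag{9}$$

From now on, $Q_N$ denotes the continuous right side of (9). Then $o+Q_N$ is regular: absorb the constant into $h_1$ as a linear term, and take $\phi(\theta,C)=\sum_S(-1)^{|S\setminus C|}\psi_S(\theta)$.

By Fubini's theorem, $Q_N(u)=\int\kappa_N(g)(gQ)(u)\,dg$ for almost every $u$. Together with the continuity of $Q_N$, this has three consequences.

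1. The incentive inequalities for $Q_N$ hold a.e., and hence everywhere.
2. $Q_N(u)\to Q(u)$ at every continuity point $u$ of $q$. Indeed, $(gQ)(u')$ is uniformly close to $Q(u)$ for $g$ near $I$ and $u'$ near $u$, and the mass of the other $g$ tends to zero.
3. Every value of $Q_N$ lies within $\varepsilon_N=\int\kappa_N(g)\|g-I\|\,dg$ of $\Delta-o$, and $\varepsilon_N\to0$.

Since $\Delta-o$ contains the ball of radius $r$ in $E$, the map
$$p_N=o+\frac{Q_N}{1+\varepsilon_N/r}$$
is $\Delta$-valued. It is admissible by Lemma 6. It converges to $q$ at every continuity point, hence a.e. by Lemma 5. Note that $p_N$ is anonymous if $q$ is. It is also neutral if $q$ is, because $\kappa_N$ is invariant under conjugation.

**(b)** There is a constant $\omega>0$ with $\int_{\mathbb S}\theta\,\mathbf 1[v\cdot\theta>0]\,d\theta=\omega v$ for all $v\in\mathbb S$. So if $p$ has data $(h_i,\phi)$, then $p+A(1+\omega)\sum_iu_i$ has data $(h_i+A|\cdot|,\ \phi+A|C|)$. For large $A$, these are convex and nondecreasing, respectively. Take $t=nA(1+\omega)/r$. By Lemma 7, $(p+t\,q^{\rm ball})/(1+t)$ is a Gibbard mixture. ∎

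## 5. Proof of Theorem 2

### (a) Three alternatives

Gibbard mixtures form a closed set, so by Theorem 1 it suffices to treat an admissible map $p$.

Replacing $\phi(\theta,C)$ by $\frac12[\phi(\theta,C)-\phi(-\theta,[n]\setminus C)]$ does not change $p$. We may therefore assume that $\partial_i\phi(-\theta,[n]\setminus C)=\partial_i\phi(\theta,C)$. Then $b_i(\theta)=\min_C\partial_i\phi(\theta,C)$ is continuous and even.

For $m=3$, the set $\mathbb S\cap v^\perp$ consists of two points $\pm\theta$. Each other voter can be placed on either side of the line $\mathbb Rv$. Thus (2) says
$$\nabla^2h_i(v)+2b_i(\theta)\,\theta\theta^\top\succeq0.$$
Replace $\phi(\theta,C)$ by $\phi(\theta,C)-\sum_{i\in C}b_i(\theta)$, and replace $h_i(v)$ by $h_i(v)+\int(v\cdot\theta)_+b_i(\theta)\,d\theta$. The map $p$ is unchanged, and the new $\phi$ is nondecreasing. The new $h_i$ has the displayed matrix as its Hessian, so it is convex. Lemma 7 applies. ∎

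### Two-voter interactions

Both counterexamples use only voters 1 and 2. For an odd continuous $\psi:\mathbb S\to\mathbb R$, define
$$R_\psi(v,w)=\int_{\mathbb S}\theta\operatorname{sgn}(v\cdot\theta)\operatorname{sgn}(w\cdot\theta)\,\psi(\theta)\,d\theta,$$
$$B_\psi(v,w)=2\int_{\mathbb S\cap v^\perp}\theta\theta^\top\operatorname{sgn}(w\cdot\theta)\,\psi(\theta)\,d\theta .$$
The term $R_\psi(u_1,u_2)$ contributes $B_\psi(u_1,u_2)$ to $M_1$ and $B_\psi(u_2,u_1)$ to $M_2$. The Hessian of $|v|$ at $v\in\mathbb S$ is the projection onto $v^\perp$. Hence $R_\psi+A(u_1+u_2)$ satisfies (2) wherever the corresponding $B_\psi$ has operator norm at most $A$.

### (b) Four or more alternatives

For an SP rule $q$, put
$$\|q\|_*=\sup\big\{|\mu_{\{1,2\}}(P)|:\ P\text{ an odd polynomial},\ \|P\|_\infty\le1\big\}.$$
This vanishes for unilaterals. For a duple, expand $\alpha$ in products of signs. The coefficients have absolute value at most 1, so (6) gives $\|q\|_*\le|x-y|\le\sqrt2$. Hence a signed mixture of total absolute weight $W$ has $\|q\|_*\le\sqrt2\,W$.

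Fix $\xi\in\mathbb S$ and let
$$\psi_N(\theta)=\sqrt N\,(\xi\cdot\theta)\cos(N\,\xi\cdot\theta).$$
Then $\int|\psi_N|\to\infty$, by the inequality $|\cos|\ge\cos^2$ and the Riemann–Lebesgue lemma. We claim that $|R_{\psi_N}|$ and $\|B_{\psi_N}\|$ are bounded by a constant $A$ independent of $N$.

We use van der Corput's estimate: for every interval $I\subseteq[0,2\pi]$ and every $\Lambda>0$,
$$\Big|\int_Ib(t)\cos(\Lambda\cos t)\,dt\Big|=O\big(\Lambda^{-1/2}(\|b\|_\infty+\|b'\|_\infty)\big).$$
It is trivial for $\Lambda\le1$. For larger $\Lambda$, discard the set where $|\sin t|<\Lambda^{-1/2}$ and integrate by parts on the rest.

Since $d\ge3$, the uniform measures on $\mathbb S$ and on $\mathbb S\cap v^\perp$ are averages of uniform measures on great circles. A great circle can be parametrized so that $\xi\cdot\theta(t)=s\cos t$ with $0\le s\le1$. The sign factors are piecewise constant, with at most five pieces. So each circle contributes $O(\sqrt N\,s\,(Ns)^{-1/2})=O(1)$ to each entry, and contributes zero if $s=0$. This proves the claim.

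Therefore
$$q_N=o+\frac r{3A}\big(R_{\psi_N}(u_1,u_2)+A(u_1+u_2)\big)$$
is an SP rule, and $\|q_N\|_*=\frac r{3A}\int|\psi_N|\to\infty$. For large $N$ it is not a Gibbard mixture.

Finally, the SP rules form a closed convex subset of $L^2$. Each subset $\{\|q\|_*\le W\}$ is closed. It has empty relative interior: if $q$ belongs to it and $\varepsilon>0$, then $(1-\varepsilon)q+\varepsilon q_N$ lies outside it for large $N$. By Baire's theorem, a generic SP rule has $\|q\|_*=\infty$. ∎

### (c) Five or more alternatives

Write
$$\square q(u)=\sum_{s_1,s_2=\pm1}s_1s_2\,q(s_1u_1,s_2u_2,u_3,\dots,u_n).$$
This operation annihilates unilaterals, and $|\square g_{ab}|\le2\sqrt2$. Also, (3) implies $q_a+q_b\ge\lambda_{ab}$. So every rule that is a.e. of the form (3) satisfies
$$|\square q|\ \le\ 3\sum_{a<b}\operatorname*{ess\,inf}\,(q_a+q_b)\quad\text{a.e.} \tag{10}$$
We construct an SP rule that violates (10).

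*Step 1: a menu that can avoid every pair of alternatives.* Let $\Pi\subset E$ be the plane with orthonormal basis
$$\xi=\sqrt{2/m}\,\big(\cos\tfrac{2\pi a}m\big)_a,\qquad \zeta=\sqrt{2/m}\,\big(\sin\tfrac{2\pi a}m\big)_a.$$
The vectors $\delta_a$ project to the vertices of a regular $m$-gon in $\Pi$.

For each pair $\{a,b\}$, there is a lottery $x^{ab}$ that avoids $a$ and $b$ and whose projection has norm less than $r$. If $m\ge6$, deleting two vertices leaves no angular gap larger than $\pi$, so the projection can be $0$. If $m=5$, two of the remaining vertices are nonadjacent, and their midpoint has norm $\sqrt{2/5}\cos(2\pi/5)<0.2<r$.

Let $K\subseteq\Delta-o$ be the convex hull of the ball of radius $r$ and the points $x^{ab}-o$. Its support function $h_K$ equals $r|v|$ on an open cone $\mathcal N\supset\Pi\setminus\{0\}$. Fix $\tau\in(0,1)$ such that
$$\mathcal N'=\{v\ne0:\operatorname{dist}(v,\Pi)\le\tau|v|\}\subset\mathcal N.$$
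For $v\in\mathbb S$, let $f(v)$ maximize $v\cdot x$ over $x\in K$. As $v$ tends to the direction of $-\delta_a-\delta_b$, coordinates $a$ and $b$ of $o+f(v)$ tend to zero.

*Step 2: a large interaction whose curvature is bounded outside $\mathcal N'$.* Let $E'=E\cap\xi^\perp$, and write vectors as $v=v'+v_\xi\xi$ with $v'\in E'$. Choose a real even Schwartz function $\rho$ on $E'$ whose Fourier transform $\tilde\rho$ is nonnegative, positive at $\zeta$, and compactly supported in the open cone
$$\{y\in E':\operatorname{dist}(y,\mathbb R\zeta)<\tau|y|\}.$$
For $0<\varepsilon<1$, define
$$\Xi(y+s\xi)=\rho(y)\,\frac{\mathbf 1[\varepsilon\le|s|\le1]}s,\qquad \psi(\theta)=\int_0^\infty t^d\,\Xi(t\theta)\,dt .$$
The function $\psi$ is odd, and it is continuous by dominated convergence. In polar coordinates,
$$R_\psi(v,w)=\int_Ex\operatorname{sgn}(v\cdot x)\operatorname{sgn}(w\cdot x)\,\Xi(x)\,dx,$$
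$$B_\psi(v,w)=2\int_{v^\perp}xx^\top\operatorname{sgn}(w\cdot x)\,\Xi(x)\,dx .$$
Using $|z|=\frac1\pi\int_{\mathbb R}(1-\cos tz)\,t^{-2}dt$ and $\tilde\rho(0)=0$, we obtain
$$\zeta\cdot R_\psi(\zeta,\xi)=2\log\frac1\varepsilon\int_{E'}|\zeta\cdot y|\,\rho(y)\,dy=-\frac2\pi\log\frac1\varepsilon\int_{\mathbb R}\frac{\tilde\rho(t\zeta)}{t^2}\,dt .$$
Hence
$$|R_\psi(\zeta,\xi)|\to\infty\quad\text{as }\varepsilon\to0. \tag{11}$$

**Claim.** There is a constant $A>0$, independent of $\varepsilon$, such that $\|B_\psi(v,w)\|\le A$ for all $v\in\mathbb S\setminus\mathcal N'$ and $w\in\mathbb S\setminus\{\pm v\}$.

To prove the claim, note that $\operatorname{dist}(v',\mathbb R\zeta)>\tau$. So $|v'|>\tau$, and $\tilde\rho$ vanishes near the line $\mathbb Rv'$. By the Fourier slice theorem, every polynomial multiple of $\rho$ integrates to zero over every affine hyperplane of $E'$ orthogonal to $v'$.

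Adding a multiple of $v$ to $w$ does not change $B_\psi(v,w)$, so assume $w'\perp v'$. Put
$$Y=E'\cap(v')^\perp,\qquad \eta=\xi-v_\xi v'/|v'|^2.$$
Then $|\eta|<1/\tau$, and $v^\perp$ consists of the points $x=y+s\eta$ with $y\in Y$ and $s\in\mathbb R$. At such a point, $w\cdot x=w'\cdot y+sw_\xi$. Define
$$\Lambda_s(y)=xx^\top\rho(x-s\xi),\qquad J(s,t)=\int_Y\Lambda_s(y)\operatorname{sgn}(w'\cdot y+t)\,dy .$$
We have just shown that $\int_Y\Lambda_s=0$ for every $s$. Moreover,
$$B_\psi(v,w)=2|\eta|\int_\varepsilon^1\big[J(s,sw_\xi)-J(-s,-sw_\xi)\big]\frac{ds}s .$$

If $w'=0$, then $J=0$. Otherwise, rescale $w$ so that $|w'|=1$. Both $\Lambda_s$ and $\partial_s\Lambda_s$ decay rapidly in $y$, uniformly in $v$ and in $|s|\le1$. Hence $J$ is Lipschitz in $(s,t)$ with a uniform constant. Because $\Lambda_s$ has integral zero, we also have
$$\|J(s,t)\|\le2\int_{|y|\ge|t|}\|\Lambda_s(y)\|\,dy=O(1/|t|).$$
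The bracket is therefore $O\big(s+\min\{|sw_\xi|,|sw_\xi|^{-1}\}\big)$. Its integral against $ds/s$ over $(0,1)$ is bounded independently of $w_\xi$. This proves the claim.

*Step 3: the rule.* The vector $c=R_\psi(v,v)=\int\theta\psi(\theta)\,d\theta$ does not depend on $v$. For $u\in\mathbb S^n$, put
$$Z(u)=R_\psi(u_1,u_2)-c+A(u_1+u_2).$$
This map is continuous, and $|Z(u)|=2A$ when $u_1=u_2$. For $t>0$, set $\lambda=\frac12-mAt$ and
$$q(u)=o+\lambda\big(f(u_1)+f(u_2)\big)+tZ(u).$$
Given $\varepsilon$, choose $t$ so small that $\lambda>0$ and $t\sup\|B_\psi\|\le\lambda r$. The supremum is finite because $\psi$ is bounded.

We check that $q$ is SP. Fix $u_2$ and write $Z=\nabla H(u_1)$ with $H$ 1-homogeneous, as in Lemma 6. Outside $\mathcal N'$, the function $H$ is locally convex by the claim, and $h_K$ is convex. On $\mathcal N$, the function $\lambda h_K+tH=\lambda r|\cdot|+tH$ is locally convex by the choice of $t$. So $\lambda h_K+tH$ is convex on every line missing the origin, and hence on $E$. It is 1-homogeneous and has the subgradient $\lambda f(v)+t\nabla H(v)$ at $v$. This gives voter 1's incentive constraints. Voter 2 is symmetric.

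The map $q$ is $\Delta$-valued, because (4) gives
$$q_a(u)\ge q_a(u^a)\ge\frac1m-\frac{2\lambda}m-2At=0.$$

Now let both reports tend to the direction of $-\delta_a-\delta_b$. By Step 1, $\operatorname{ess\,inf}(q_a+q_b)\le8At$. On the other hand, $\square q=4tR_\psi$, which is continuous. So (10) would imply $|R_\psi(\zeta,\xi)|\le6\binom m2A$. This contradicts (11) for small $\varepsilon$. ∎

## 6. Proof of Theorem 3

Let $p=p_N$ be one of the anonymous approximants from Section 4. By (9),
$$p(u)=\text{const}+\sum_if(u_i)+\sum_{|S|\ge2}R_S(u),$$
after rescaling the $R_S$. The same $f$ serves every voter. Each $R_S$ is odd in each report from $S$ and independent of the other reports.

Put $\chi(v)=f(v)+f(-v)$. We obtain the following locality identity:
$$p(v,u_{-i})+p(-v,u_{-i})-\chi(v)\quad\text{does not depend on }v. \tag{12}$$
Compare $v=u_i$ with $v=\delta_a$. By (4), $p_a(-u_i,u_{-i})\ge p_a(-\delta_a,u_{-i})$. Therefore
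$$p_a(u_i,u_{-i})-p_a(\delta_a,u_{-i})\le\chi_a(u_i)-\chi_a(\delta_a).$$

Let $F^N(v)=p(v,\dots,v)$. This one-voter rule is SP, as one sees by changing the reports one at a time. Summing the last inequality as the voters move successively to $\delta_a$ gives
$$p_a(u)\le F^N_a(\delta_a)+\sum_i\big[\chi_a(u_i)-\chi_a(\delta_a)\big].$$

The map $v\mapsto R_S(v,\dots,v)$ is odd when $|S|$ is odd, and constant when $|S|$ is even. So $F^N(v)+F^N(-v)-n\chi(v)$ is constant. Substituting this gives
$$p_a(u)\le\frac1n\sum_i\big[F^N_a(u_i)+F^N_a(-u_i)\big]-F^N_a(-\delta_a).$$
Drop the last term, and let $F$ be a cluster point of $(F^N)$ in the product topology. Then $F$ is SP, and it is neutral if $q$ is. Since $p_N\to q$ at every continuity point of $q$, the theorem follows. ∎

## 7. Proof of Theorem 4

The instances are variants of those used for ordinal rules in [2, 8]. We may assume that $m$ is large.

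Represent each preference by its normalized utility vector with minimum zero. Averaging over permutations of voters and alternatives preserves SP and does not increase distortion. So assume that $q$ is anonymous and neutral, and take $F$ from Theorem 3.

If $v_b>v_a$, then $F_b(v)\ge F_a(v)$, since otherwise swapping $a$ and $b$ would be a profitable misreport. Hence, if a tie-free $v$ ranks $a$ in position $j$,
$$F_a(v)\le\frac1j,\qquad F_a(-v)\le\frac1{m+1-j}. \tag{13}$$
Let $K\subseteq\Delta$ be the closed convex hull of the range of $F$. It is invariant under permutations. Put
$$\beta_j=\max_{x\in K}(x_1+\dots+x_j).$$
This sequence is nondecreasing and lies in $[0,1]$.

**The profile.** Fix an alternative $*$ and integers $1\le k\le m/4$ and $1\le s\le n$.

- Each of $s$ *special* voters has utility $1$ on a set $X_i$ of $k$ alternatives, utility $\frac12$ on a disjoint set $Y_i\ni *$ of $k$ alternatives, and utility $0$ elsewhere. In the unit-sum case, divide these utilities by $3k/2$.
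- Each other voter has utility $1$ for one favorite different from $*$, and utility $0$ elsewhere.

Distribute the sets $(X_i\cup Y_i)\setminus\{*\}$ cyclically over the other $m-1$ alternatives, and do the same for the favorites. Each $b\neq *$ then lies in at most $2ks/(m-1)+1$ of these sets. It is the favorite of at most $n/(m-1)+1$ non-special voters. Let $W(b)$ denote the total utility of $b$.

Approach this profile through tie-free continuity points of $q$ at which the special voters rank $*$ in position $2k$ and the other voters rank it in position $\lceil m/2\rceil$. This is possible by Lemma 5, because the rank conditions define an open set whose closure contains the profile.

**The probability of $*$.** For a special voter $i$, let $x$ be a limit point of $F(u_i)$ along this sequence. By SP, $x$ maximizes $x(X_i)+\frac12x(Y_i)$ over $K$, and this maximum is at least $\beta_k$. Therefore
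$$\beta_k\le x(X_i\cup Y_i)-\tfrac12x(Y_i)\le\beta_{2k}-\tfrac12x(Y_i).$$
Since $*$ is ranked last within $Y_i$,
$$x_*\le \frac{x(Y_i)}k\le\frac{2(\beta_{2k}-\beta_k)}k.$$
By (13), every other term $F_*(\pm u_i)$ in Theorem 3 is at most $2/m$. Passing to the limit gives
$$\frac1{\text{distortion}}\ \le\ \frac{2s(\beta_{2k}-\beta_k)}{nk}+\frac4m+\frac{\max_{b\ne *}W(b)}{W(*)}. \tag{14}$$

**Unit-range utilities.** Take $k=\lceil m^{1/3}\rceil$ and $s=\lceil n/k\rceil$. Then $W(*)=s/2$. Since $n\ge m$, every other alternative has $W(b)=O(n/m)$. The right side of (14) is $O(k^{-2}+k/m)=O(m^{-2/3})$.

**Unit-sum utilities.** Here $W(*)=s/(3k)$, and every other alternative has $W(b)=O(n/m)$. Let $L=\lfloor\frac13\log_2m\rfloor$. The differences $\beta_{2k}-\beta_k$ for $k=1,2,4,\dots,2^{L-1}$ sum to at most 1. Choose such a $k$ with $\beta_{2k}-\beta_k\le1/L$, and take
$$s=\big\lceil nk\sqrt{L/m}\,\big\rceil.$$
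Since $k\le m^{1/3}$, we have $s\le n$ for large $m$. All three terms in (14) are then $O(1/\sqrt{mL})$, so the distortion is $\Omega(\sqrt{m\log m})$. ∎

## References

1. S. Barberà, A. Bogomolnaia, H. van der Stel. Strategy-proof probabilistic rules for expected utility maximizers. *Mathematical Social Sciences* 35 (1998).
2. U. Bhaskar, V. Dani, A. Ghosh. Truthful and near-optimal mechanisms for welfare maximization in multi-winner elections. *AAAI* 2018.
3. U. Bhaskar, A. Ghosh. On the welfare of cardinal voting mechanisms. *FSTTCS* 2018.
4. C. Boutilier, I. Caragiannis, S. Haber, T. Lu, A. Procaccia, O. Sheffet. Optimal social choice functions: a utilitarian view. *Artificial Intelligence* 227 (2015).
5. B. Dutta, H. Peters, A. Sen. Strategy-proof cardinal decision schemes. *Social Choice and Welfare* 28 (2007).
6. S. Ebadian, A. Kahng, D. Peters, N. Shah. Optimized distortion and proportional fairness in voting. *ACM Transactions on Economics and Computation* (2024). arXiv:2205.15760.
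7. A. Filos-Ratsikas. *Social Welfare in Algorithmic Mechanism Design Without Money.* PhD thesis, Aarhus University, 2015.
8. A. Filos-Ratsikas, P. B. Miltersen. Truthful approximations to range voting. *WINE* 2014. arXiv:1307.1766.
9. A. Gibbard. Manipulation of schemes that mix voting with chance. *Econometrica* 45 (1977).
10. A. Gibbard. Straightforwardness of game forms with lotteries as outcomes. *Econometrica* 46 (1978).
11. A. Hylland. Strategy proofness of voting procedures with lotteries as outcomes and infinite sets of strategies. Manuscript, 1980.
12. S. Lee. Maximization of relative social welfare on truthful cardinal voting schemes. arXiv:1904.00538.
13. Y. Li. Sharp bounds for truthful-in-expectation scheduling. arXiv:2611.05134.
14. J.-C. Rochet. A necessary and sufficient condition for rationalizability in a quasi-linear context. *Journal of Mathematical Economics* 16 (1987).
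15. R. Schneider. *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed. Cambridge University Press, 2014.
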